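# A uniform gap in Haagerup's characterization of injective von Neumann algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Okayasu proved that a von Neumann algebra $N$ is injective if $\|T\|_{\rm dec}=\|T\|_{\rm cb}$ for all $T:\ell^\infty_3\to N$. We show that the inequality $\|T\|_{\rm dec}\le 1.001\,\|T\|_{\rm cb}$ suffices. On $\ell^\infty_n$, the largest ratio of the two norms is at least $n^{1/4-o(1)}$, uniformly over all non-injective $N$. The main step is that non-injective II$_1$ factors are uniformly non-amenable. We also show that no such gap exists for $C^*$-algebras and the weak expectation property.

## 1. Introduction

For a $C^*$-algebra $A$, put
$$\Delta_n(A)=\sup\{\|T\|_{\rm dec}/\|T\|_{\rm cb}\ :\ 0\ne T:\ell^\infty_n\to A\}.$$
This number is nondecreasing in $n$ and lies between $1$ and $\sqrt n$.

**Previous results.** Haagerup [H] proved that $\Delta_n(N)=1$ for all $n$ if the von Neumann algebra $N$ is injective, and that $\Delta_n(N)\to\infty$ otherwise. He showed that $\Delta_2(N)=1$ always, and asked whether $\Delta_3(N)=1$ implies injectivity. After partial results of Junge–Le Merdy [JL] and Pisier [P2], Okayasu [Ok] answered this affirmatively. For $C^*$-algebras, Pisier [P2] proved that the weak expectation property (WEP) is equivalent to $\Delta_n(A)=1$ for all $n$, as Haagerup had announced.

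These results are qualitative. To my knowledge, there was no fixed $n$ for which $\Delta_n(N)$ was known to be bounded away from $1$ over all non-injective $N$.

**New results.**

**Theorem A.** *There is an absolute constant $C$ such that every non-injective von Neumann algebra $N$ satisfies*
$$\Delta_3(N)>1.001,\qquad \Delta_n(N)\ge n^{1/4}e^{-C\sqrt{\log n}}\quad(n\ge3).$$

For a tuple $u=(u_1,\dots,u_n)$ of unitaries, put
$$\lambda(u)=\frac1n\Big\|\sum_i u_i\otimes\bar u_i\Big\|_{\min}.$$
Connes [C] proved that a non-injective II$_1$ factor contains some tuple with $\lambda(u)<1$. We make both the length and the gap universal.

**Theorem B.** *Let $M$ be a non-injective II$_1$ factor.*

1. *There are unitaries $u,v\in M$ with $\|1+u\otimes\bar u+v\otimes\bar v\|_{\min}\le 3-\frac1{162}$.*
2. *For each $n$, there is a tuple $w$ of unitaries in $M$ with $\lambda(w)\le n^{-1/2}e^{C\sqrt{\log n}}$. Its length is at most $n$ and depends only on $n$, and $C$ is absolute.*

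The exponent $1/2$ in (2) is optimal, since every $n$-tuple has $\lambda\ge2\sqrt{n-1}/n$ (see [P1]). I do not claim that the constant $1.001$ or the exponent $1/4$ in Theorem A is optimal.

The uniformity is special to von Neumann algebras.

**Theorem C.** *For every $n$ and $\varepsilon>0$ there is a $C^*$-algebra $A$ without the WEP such that $\Delta_n(A)\le1+\varepsilon$.*

Theorems A–C use neither [Ok] nor any result on single generation.

**Idea of the proof.** Let $\gamma$ be the best gap $1-\lambda$ among tuples of a certain fixed length in corners of $M$. Then any two matrix subfactors lie, up to an error $O(\gamma^{1/4})$, in a third. Merging along a binary tree shows that every $n$-tuple has gap $O(\sqrt\gamma\log^2n)$. On the other hand, expanders amplify a gap of order $\gamma$ to $1/2$ with $n$ polynomial in $1/\gamma$. The two estimates are incompatible if $\gamma$ is small and positive.

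## 2. Notation and quoted results

We identify $T:\ell_n^\infty\to A$ with the tuple $x=(Te_i)\in A^n$. We write $\|x\|_A$ for its decomposable norm with range $A$.

If unitaries $u_i$ act on $H$, then $\lambda(u)$ is the norm of $\frac1n\sum\operatorname{Ad}u_i$ on the Hilbert–Schmidt class $S_2(H)$. Repeating a tuple does not change $\lambda$. The tuple of all products $u_iv_j$ has $\lambda\le\lambda(u)\lambda(v)$.

**(Q1) Decomposable norms** [H, P2]. We have $\|x\|_{\rm cb}=\sup\|\sum U_i\otimes x_i\|$, over unitary matrices $U_i$, and
$$\|x\|_A=\inf\Big\{\Big\|\sum a_i^*a_i\Big\|^{1/2}\Big\|\sum b_i^*b_i\Big\|^{1/2}:\ x_i=a_i^*b_i,\ a_i,b_i\in A\Big\}.$$
Completely positive (cp) contractions do not increase this norm. Hence $\Delta_n(B)\le\Delta_n(A)$ if the subalgebra $B$ is the range of a cp contractive projection on $A$. In a direct sum, the norm is the maximum over the summands. The bidual of $(A^n,\|\cdot\|_A)$ is $((A^{**})^n,\|\cdot\|_{A^{**}})$.

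**(Q2) Haagerup's inequality** [H]. For minimal tensor norms,
$$\Big\|\sum a_i\otimes\bar b_i\Big\|^2\le\Big\|\sum a_i\otimes\bar a_i\Big\|\,\Big\|\sum b_i\otimes\bar b_i\Big\|.$$

**(Q3) Connes' criteria** [C]; see also [H]. A II$_1$ factor is injective if $\lambda(u)=1$ for all its unitary tuples. A von Neumann algebra with separable predual is injective if almost every factor in its central decomposition is injective.

**(Q4) Popa's local quantization** [Po2, A.1]. Let $Y$ be a finite subset of a II$_1$ factor and let $\varepsilon>0$. There is a projection $q\ne0$ with $\|qyq-\tau(y)q\|_2\le\varepsilon\|q\|_2$ for all $y\in Y$.

The errors can also be made small in operator norm. Indeed, each projection $1_{(\sqrt\varepsilon,\infty)}(|qyq-\tau(y)q|)$ has trace at most $\varepsilon\tau(q)$. If $\varepsilon|Y|<1$, removing their join from $q$ leaves a projection $q'\neq0$ with $\|q'yq'-\tau(y)q'\|\le\sqrt\varepsilon$.

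**(Q5) Friedman's theorem** [F]. Let $d\ge4$ be even and $\varepsilon>0$. For all large $k$ there are $k\times k$ permutation matrices $S_1,\dots,S_{d/2}$ such that $\sum(S_i+S_i^*)$ has norm at most $2\sqrt{d-1}+\varepsilon$ on the orthogonal complement of the constants.

In particular, there are $d$ permutation matrices whose average $G$ satisfies $\|G-J\|\le2/\sqrt d$. Throughout, $J$ is the projection onto the constants.

**(Q6) Quantum expanders** (Pisier [P1, §1], building on work of Hastings). There are absolute constants $r\in\mathbb N$ and $\beta>0$ with the following property. For all $m\ge r$ and $k\ge1$ there is a finite set $\Omega\subset U(k)^m$ with $|\Omega|\ge e^{\beta mk^2}$ such that:

- (a) $\|\frac1m\sum_j s_jys_j^*\|_2\le\frac12\|y\|_2$ for all $s\in\Omega$ and all traceless $y\in\mathbb M_k$;
- (b) $\|\sum_j s_j\otimes\bar t_j\|\le m/2$ for distinct $s,t\in\Omega$.

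The following observation is due to Haagerup.

**Lemma 2.1.** *If $N$ has a tracial state $\tau$ and $u$ is an $n$-tuple of unitaries in $N$, then $\Delta_n(N)\ge\lambda(u)^{-1/2}$.*

*Proof.* If $u_i=a_i^*b_i$, then
$$n=\sum\tau(u_i^*a_i^*b_i)\le\tau\Big(\sum a_i^*a_i\Big)^{1/2}\tau\Big(\sum b_i^*b_i\Big)^{1/2}.$$
Thus $\|u\|_N\ge n$. By (Q1) and (Q2), $\|u\|_{\rm cb}\le n\lambda(u)^{1/2}$. ∎

## 3. Uniform non-amenability

Let $(M,\tau)$ be a II$_1$ factor. A *matrix subfactor* is a unital copy of some $\mathbb M_k$ in $M$. Distances in $M$ are measured in $\|\cdot\|_2$, and $E_F$ is the trace-preserving expectation onto $F$.

With $r$ as in (Q6), fix the absolute constants
$$D=4r,\qquad K=2\sqrt{2D}\,(D+1).$$
Define
$$\gamma(M)=\sup\{1-\lambda(u):\ p\in M\text{ a nonzero projection},\ u\in\mathcal U(pMp)^{D+1}\}.$$
Clearly $\gamma(pMp)\le\gamma(M)\le1$.

The first lemma keeps track of the constants in Popa's proof [Po1] of Connes' theorem.

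**Lemma 3.1.** *Let $\delta>K^{1/2}\gamma(M)^{1/4}$. Any self-adjoint contractions $x_1,\dots,x_D\in M$ lie within distance $\delta$ of a common matrix subfactor.*

*Proof.* Choose $\gamma'>\gamma(M)$ and $\eta$ with $K\sqrt{\gamma'}<\eta<\delta^2$.

*Step 1: an almost invariant finite-rank projection.* Put $w_0=1$ and $w_i=x_i+\mathrm i(1-x_i^2)^{1/2}$. Then $\lambda(w)^2>1-2\gamma'$. Since $\sum\operatorname{Ad}w_i$ preserves self-adjointness, there is a self-adjoint unit vector $\xi\in S_2(L^2M)$ with
$$\Big\|\sum_{i=0}^Dw_i\xi w_i^*\Big\|_{\rm HS}^2\ge(D+1)^2(1-2\gamma').$$
Unit vectors $\zeta_0,\dots,\zeta_D$ satisfy $\sum_{i<j}\|\zeta_i-\zeta_j\|^2=(D+1)^2-\|\sum\zeta_i\|^2$. As $x_i=\operatorname{Re}w_i$, it follows that
$$\sum_i\|[x_i,\xi]\|_{\rm HS}^2\le\sum_i\|[w_i,\xi]\|_{\rm HS}^2\le2(D+1)^2\gamma'.$$

For $s>0$ let $P_s=1_{(s,\infty)}(\xi^2)$, so that $\int_0^\infty\operatorname{Tr}P_s\,ds=1$. Work in an eigenbasis of $\xi$, with eigenvalues $t_a$. For a contraction $x$, Cauchy–Schwarz gives
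$$\int_0^\infty\|[x,P_s]\|_{\rm HS}^2\,ds=\sum_{a,b}|x_{ab}|^2|t_a^2-t_b^2|\le\|[x,\xi]\|_{\rm HS}\|x\xi+\xi x\|_{\rm HS}\le2\|[x,\xi]\|_{\rm HS}.$$
The sum of the right-hand sides over $x=x_1,\dots,x_D$ is at most $K\sqrt{\gamma'}$. So some nonzero finite-rank projection $P$ satisfies
$$\sum_i\|[x_i,P]\|_{\rm HS}^2<\eta\operatorname{Tr}P.\tag{1}$$
After a small perturbation, the range of $P$ has an orthonormal basis $b_1,\dots,b_l\in M$.

*Step 2: a matrix algebra in a corner.* Apply the operator-norm form of (Q4) to the elements $b_a^*x_i^jb_c$, for $j=0,1,2$. Below, $o(1)$ tends to zero with the error in (Q4), while $P$ stays fixed.

The row $b=(b_1q,\dots,b_lq)$ satisfies $b^*b=1_l\otimes q+o(1)$ in $\mathbb M_l(qMq)$. Put $v=b(b^*b)^{-1/2}$. Then, in operator norm,
$$v_a^*v_c=\delta_{ac}q,\qquad v_a^*x_i^jv_c=\tau(b_a^*x_i^jb_c)\,q+o(1).$$
Thus $F=\operatorname{span}\{v_av_c^*\}$ is a copy of $\mathbb M_l$ whose unit $e$ has trace $l\tau(q)$. Moreover $\operatorname{dist}(ex_ie,F)^2=o(1)\tau(q)$, and
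$$\|[x_i,e]\|_2^2=2\tau(ex_i^2)-2\tau((ex_ie)^2)=\tau(q)\big(\|[x_i,P]\|_{\rm HS}^2+o(1)\big).$$
The sum of these two quantities is the squared distance from $x_i$ to $F\oplus(1-e)M(1-e)$. By (1), we can therefore arrange that
$$\sum_i\operatorname{dist}\big(x_i,\ F\oplus(1-e)M(1-e)\big)^2\le\eta\,\tau(e).\tag{2}$$

*Step 3: exhaustion.* Consider families $(F_\alpha)$ of matrix algebras with mutually orthogonal nonzero units $e_\alpha$, such that (2) holds for $F=\bigoplus F_\alpha$ and $e=\sum e_\alpha$. The nearest point to $x_i$ in (2) is
$$\sum_\alpha E_{F_\alpha}(e_\alpha x_ie_\alpha)+(1-e)x_i(1-e).$$
This converges in $\|\cdot\|_2$ along chains of families, so Zorn's lemma gives a maximal family.

Suppose $p=1-e\ne0$. Since $\gamma(pMp)\le\gamma(M)$, Steps 1 and 2 apply to the elements $px_ip$ of $pMp$. They give a new summand, and (2) is unaffected by renormalizing the trace. The old and new errors are orthogonal, so the enlarged family satisfies (2). This contradicts maximality.

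Hence $e=1$ and $\operatorname{dist}(x_i,\bigoplus F_\alpha)\le\sqrt\eta<\delta$. Keep finitely many summands, and cut their matrix units down slightly so that the minimal projections have rational trace. This can be done keeping all distances below $\delta$. The resulting algebra is contained in a matrix subfactor. ∎

For a matrix subfactor $F\cong\mathbb M_l$, let $e_F$ be the projection of $L^2M$ onto $F$. Then $\xi_F=e_F/l$ is a unit vector in $S_2(L^2M)$. Computing in an orthonormal basis of $F$ consisting of unitaries gives, for $u\in\mathcal U(M)$,
$$\langle u\xi_Fu^*,\xi_F\rangle=\|E_F(u)\|_2^2=1-\operatorname{dist}(u,F)^2.\tag{3}$$
In particular $\|u\xi_Fu^*-\xi_F\|_{\rm HS}=\sqrt2\operatorname{dist}(u,F)$.

**Lemma 3.2 (merging).** *Let $\delta$ be as in Lemma 3.1, and let $F_1,F_2$ be matrix subfactors. There is a matrix subfactor $F$ such that every contraction in $F_1\cup F_2$ is within $8\delta$ of $F$.*

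*Proof.* In each of $F_1,F_2$ choose $r$ unitaries satisfying (Q6)(a). Apply Lemma 3.1 to their $4r=D$ real and imaginary parts. This gives $F$ within $2\delta$ of all $2r$ unitaries.

Let $s_1,\dots,s_r$ be the unitaries chosen in $F_1\cong\mathbb M_k$. The conjugation representation of $\mathcal U(F_1)$ on $S_2(L^2M)$ is a multiple of the one on $\mathbb M_k$. Let $\xi'$ be the component of $\xi_F$ orthogonal to its invariant vectors. By (Q6)(a) and (3),
$$\tfrac12\|\xi'\|\le\Big\|\xi_F-\frac1r\sum_js_j\xi_Fs_j^*\Big\|\le2\sqrt2\,\delta.$$
So every $u\in\mathcal U(F_1)$ satisfies $\sqrt2\operatorname{dist}(u,F)\le2\|\xi'\|\le8\sqrt2\,\delta$. Contractions in $F_1$ are convex combinations of unitaries. The same argument applies to $F_2$. ∎

**Proposition 3.3.** *Every $n$-tuple $u$ of unitaries in $M$ satisfies*
$$1-\lambda(u)\le K\sqrt{\gamma(M)}\,\big(2+8\lceil\log_2n\rceil\big)^2.$$

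*Proof.* Fix $\delta$ as in Lemma 3.1. We claim that any $2^j$ unitaries lie within $(2+8j)\delta$ of a common matrix subfactor. For $j=0$, apply Lemma 3.1 to the real and imaginary parts.

For the inductive step, choose $F_1,F_2$ for the two halves of the tuple and merge them into $F$ by Lemma 3.2. If $u_i$ belongs to the $a$-th half, then
$$\operatorname{dist}(u_i,F)\le\|u_i-E_{F_a}(u_i)\|_2+\operatorname{dist}(E_{F_a}(u_i),F)\le\operatorname{dist}(u_i,F_a)+8\delta.$$
This proves the claim.

Take $j=\lceil\log_2n\rceil$. By (3), $\lambda(u)\ge1-(2+8j)^2\delta^2$. Now let $\delta$ decrease to $K^{1/2}\gamma(M)^{1/4}$. ∎

The opposing estimate is the derandomized squaring of Rozenman and Vadhan [RV].

**Lemma 3.4.** *There is an absolute constant $C_1$ with the following property. Suppose a II$_1$ factor contains a $(D+1)$-tuple of unitaries with $1-\lambda\ge g>0$. Then it contains an $n$-tuple of unitaries with $\lambda\le\frac12$ and $\log n\le C_1(1+\log(1/g))$.*

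*Proof.* By (Q5) there is $k_0$ such that, for each $k\ge k_0$, there are $64$ permutations $\sigma_j$ of $\{1,\dots,k\}$ whose average matrix $G$ satisfies $\|G-J\|\le\frac14$. Then $G=\frac34J+\frac14G'$, where $G'=J+4(G-J)$ is a contraction.

Given a $k$-tuple $u$ of unitaries on $H$, form the $64k$-tuple $u'=(u_{\sigma_j(x)}u_x)_{j,x}$. Put $U_x=\operatorname{Ad}u_x$, and define isometries $V,W:S_2(H)\to\ell^2_k\otimes S_2(H)$ by
$$V\xi=k^{-1/2}(U_x\xi)_x,\qquad W\xi=k^{-1/2}(U_x^*\xi)_x.$$
The averaging operator of $u'$ is $W^*(G\otimes1)V$, while $W^*(J\otimes1)V=(\frac1k\sum U_x)^2$. Hence $\lambda(u')\le\frac34\lambda(u)^2+\frac14$. If $\lambda(u)\ge\frac12$, this gives
$$1-\lambda(u')\ge\tfrac98\,(1-\lambda(u)).$$
Repeat the initial tuple $k_0$ times and iterate. We reach $\lambda\le\frac12$ after at most $1+\log(1/g)/\log(9/8)$ steps. ∎

**Theorem 3.5.** *For each $\varepsilon>0$ there is an integer $m(\varepsilon)$ such that every non-injective II$_1$ factor contains an $m(\varepsilon)$-tuple of unitaries with $\lambda\le\varepsilon$.*

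*Proof.* Let $M$ be non-injective and put $\gamma=\gamma(M)$. By (Q3) and Proposition 3.3, $\gamma>0$. So some corner $pMp$ contains a $(D+1)$-tuple with $1-\lambda\ge\gamma/2$. By Lemma 3.4, it contains an $n$-tuple with $\lambda\le\frac12$ and $\log n\le C_1(1+\log(2/\gamma))$.

Proposition 3.3, applied to $pMp$, now gives
$$\tfrac12\le C_2\sqrt\gamma\,\big(1+\log(2/\gamma)\big)^2$$
with $C_2$ absolute. The right side tends to $0$ as $\gamma\to0$. Hence $\gamma$ is bounded below, and $n$ above, by absolute positive constants. Taking products, we get a tuple in $pMp$ with $\lambda\le\varepsilon/2$ and length bounded in terms of $\varepsilon$ only.

It remains to pass from $pMp$ to $M$. Let $l=\lfloor1/\tau(p)\rfloor$, and let $e$ be a projection of trace $l\tau(p)\ge\frac12$. Since $eMe\cong\mathbb M_l\otimes pMp$, it contains a tuple $(u_i)$ with the same length and the same $\lambda$.

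Put $f=1-e$. The averaging operator $\Psi$ of the unitaries $u_i\pm f$, with both signs, is within $\varepsilon/2$ of $\xi\mapsto f\xi f$. Conjugate this tuple by a unitary carrying $f$ to a projection $f'\le e$. The new averaging operator $\Psi'$ is within $\varepsilon/2$ of $\xi\mapsto f'\xi f'$. Since $ff'=0$, we get $\|\Psi\Psi'\|\le\varepsilon$.

So the product tuple has $\lambda\le\varepsilon$ and length at most some $L(\varepsilon)$. Repeat it to obtain length $m(\varepsilon)=L(\varepsilon)!$. ∎

## 4. Proof of Theorem B

Because $m(\varepsilon)$ is universal, we may first choose a matrix size $k$ in terms of $m(\varepsilon)$, then write $M=\mathbb M_k(Q)$, and then apply Theorem 3.5 to the non-injective factor $Q\subset B(H)$.

Call a unitary in $\mathbb M_k(Q)$ *monomial* if it is a permutation matrix times a diagonal unitary. Conjugation by it preserves the space of block-diagonal operators
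$$\mathcal K=\ell^2_k\otimes S_2(H)\subset S_2(\mathbb C^k\otimes H).$$
We use the same letter for a monomial unitary and for its action on $\mathcal K$, and we write $J$ for $J\otimes1$.

**Lemma 4.1.** *For a tuple $u$ of monomial unitaries, $\lambda(u)$ is the norm of $\Phi=\frac1n\sum\operatorname{Ad}u_i$ restricted to $\mathcal K$.*

*Proof.* The map $\Psi=\Phi^*\Phi$ preserves positivity and leaves $\mathcal K$ invariant. Put $c=\|\Psi|_{\mathcal K}\|=\|\Phi|_{\mathcal K}\|^2$. If $\xi\ge0$, then $\xi\le k\operatorname{diag}(\xi)$, so $\|\Psi^j\xi\|_{\rm HS}\le kc^j\|\xi\|_{\rm HS}$. Splitting a general $\xi$ into four positive parts gives $\|\Psi\|^j=\|\Psi^j\|\le4kc^j$ for all $j$. Hence $\|\Psi\|=c$. ∎

### Proof of (1)

Since $2\sqrt3<7/2$, (Q5) gives a multiple $k$ of $m(1/100)$ and $k\times k$ permutation matrices $X,Y$ such that
$$\|(1-J)\zeta\|^2\le2\big(\|\zeta-X\zeta\|^2+\|\zeta-Y\zeta\|^2\big).\tag{4}$$
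This also holds for vectors $\zeta$ with entries in a Hilbert space.

Write $M=\mathbb M_2(\mathbb M_k(Q))$. Choose $z\in\mathcal U(Q)^k$ with $\lambda(z)\le1/100$, and let $Z=\operatorname{diag}(z_1,\dots,z_k)$. On $\mathcal K$ we have $\|JZJ\|=\lambda(z)\le1/100$. Define
$$u=\begin{pmatrix}X&0\\0&Y\end{pmatrix},\qquad v=\begin{pmatrix}0&Z\\1&0\end{pmatrix}.$$
By Lemma 4.1, we must bound the norm on $\mathcal K\oplus\mathcal K$ of
$$\Phi(\xi_1,\xi_2)=(\xi_1+X\xi_1+Z\xi_2,\ \ \xi_2+Y\xi_2+\xi_1).$$

Let $\xi=(\xi_1,\xi_2)$ and $\eta=(\eta_1,\eta_2)$ be unit vectors. Let $a_1,\dots,a_6$ be the norms of
$$\xi_1-\eta_1,\quad X\xi_1-\eta_1,\quad Z\xi_2-\eta_1,\quad \xi_2-\eta_2,\quad Y\xi_2-\eta_2,\quad \xi_1-\eta_2,$$
and put $R=(\sum a_i^2)^{1/2}$. Then $R^2=6-2\operatorname{Re}\langle\Phi\xi,\eta\rangle$.

Set $\zeta=(\xi_1+\eta_2)/2$. Its distances to $\xi_1,\eta_2,\eta_1,\xi_2$ are at most
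$$a_6/2,\qquad a_6/2,\qquad a_1+a_6/2,\qquad a_4+a_6/2,$$
respectively. The squares of these numbers sum to at most $2R^2$. The triangle inequality gives
$$\|\zeta-X\zeta\|\le a_1+a_2+a_6,\qquad\|\zeta-Y\zeta\|\le a_4+a_5+a_6,$$
$$\|\zeta-Z\zeta\|\le a_1+a_3+a_4+a_6\le2R.$$
Using $(a+b+c)^2\le4a^2+4b^2+2c^2$ in (4), we get $\|(1-J)\zeta\|^2\le8R^2$. Next,
$$J\zeta=J(\zeta-Z\zeta)+JZ(1-J)\zeta+JZJ\zeta.$$
So $0.99\,\|J\zeta\|\le(2+\sqrt8)R$, and hence $\|J\zeta\|^2\le24R^2$. Thus $\|\zeta\|\le4\sqrt2R$.

Comparing $(\xi_1,\xi_2,\eta_1,\eta_2)$ with $(\zeta,\zeta,\zeta,\zeta)$ yields
$$\sqrt2\le2\|\zeta\|+\sqrt2R\le9\sqrt2R.$$
Therefore $R^2\ge1/81$, and $\|\Phi\|\le3-1/162$. ∎

### Proof of (2)

We adapt the wide zig-zag product of Ben-Aroya and Ta-Shma [BT]. An operator version appears in [JMRW].

Fix $s\ge1$ and an even $d\ge4$, and put $\mu=2/\sqrt d$. We construct a $d^{s+1}$-tuple with
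$$\lambda\le(s+3)\mu^s.\tag{5}$$
Let $\varepsilon=\mu^s/(s(s+1))$ and $m=m(\varepsilon)$. For large $k$, take $k\times k$ permutation matrices $S_1,\dots,S_d$ whose average $G$ satisfies $\|G-J\|\le\mu$.

Choose labellings $c_1,\dots,c_s:\{1,\dots,k\}\to\{1,\dots,m\}$ with the following property. Let $1\le a\le b\le s$, and let $\sigma_a,\dots,\sigma_{b-1}$ be any of our $d$ permutations. Take $x_b$ uniformly distributed and put $x_t=\sigma_t(x_{t+1})$. Then the law of $(c_a(x_a),\dots,c_b(x_b))$ is within $\varepsilon$ of uniform in $\ell^1$.

Such labellings exist for large $k$. Indeed, if all labels are independent and uniform, the $k$ strings given by the $k$ values of $x_b$ are independent and uniform. The number of conditions does not depend on $k$, so the weak law of large numbers applies.

Now write $M=\mathbb M_k(Q)$ and choose $z\in\mathcal U(Q)^m$ with $\lambda(z)\le\varepsilon$. Put $Z_t=\operatorname{diag}(z_{c_t(x)})_x$. Our tuple consists of all the unitaries
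$$S_{i_0}Z_1S_{i_1}Z_2\cdots Z_sS_{i_s}.$$
Its averaging operator on $\mathcal K$ is $W=GZ_1G\cdots Z_sG$. By the choice of labels,
$$\|JZ_aGZ_{a+1}\cdots GZ_bJ\|\le\varepsilon+\lambda(z)^{b-a+1}\le2\varepsilon.\tag{6}$$

Expand each of the $s+1$ factors $G$ in $W$ as $J+(G-J)$. The term with no $J$ has norm at most $\mu^{s+1}$. Each of the $s+1$ terms with exactly one $J$ has norm at most $\mu^s$. Group the other terms by the positions of the first and last $J$. The sum of each group has a factor as in (6), and its other factors are contractions. Hence
$$\|W\|\le\mu^{s+1}+(s+1)\mu^s+s(s+1)\varepsilon.$$
With Lemma 4.1, this proves (5).

For large $n$, take $s+1=\lfloor\sqrt{\log n}\rfloor$, and let $d$ be the largest even integer with $d^{s+1}\le n$. Then $d\ge\frac12n^{1/(s+1)}$, so
$$(s+3)\mu^s\le(s+3)\,8^{s/2}\,n^{1/(2s+2)}\,n^{-1/2}\le n^{-1/2}e^{C\sqrt{\log n}}.$$
The remaining $n$ are covered by enlarging $C$. ∎

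## 5. Proof of Theorem A

**Proposition 5.1.** *Suppose that every non-injective II$_1$ factor contains an $n$-tuple of unitaries with $\lambda\le\theta$. Then $\Delta_n(N)\ge\theta^{-1/2}$ for every non-injective von Neumann algebra $N$.*

*Proof.* By (Q1), we may replace $N$ by any non-injective subalgebra that is the range of a cp contractive projection. In particular, we may assume that $N$ is finite or properly infinite.

Suppose $N$ is properly infinite. Then $N\cong N\bar\otimes B(L^2\mathbb R)$. The continuous core $N\rtimes_\sigma\mathbb R$ is semifinite and is the fixed-point algebra of an action of $\mathbb R$ on $N\bar\otimes B(L^2\mathbb R)$. In turn, $N$ is the fixed-point algebra of the dual action on the core [T, Chapters X and XII]. An invariant mean gives unital cp projections onto both fixed-point algebras. So the core is non-injective, and we may replace $N$ by it.

Thus we may assume that $N$ is semifinite. Take projections $p$ of finite trace increasing to $1$. If every $pNp$ were injective, a point-weak* limit of projections onto these corners would show that $N$ is injective. So we may assume that $N$ has a faithful normal tracial state.

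Injectivity passes to the weak closure of an increasing union [EL, Proposition 5.7]. Hence some finitely generated von Neumann subalgebra is non-injective, and it is the range of a conditional expectation. Discarding its type I summand, we may assume that $N$ is of type II$_1$ with separable predual.

Write $N=\int^\oplus N_t\,d\nu(t)$, with II$_1$ factors $N_t$ on a fixed separable Hilbert space. Consider
$$\Sigma=\{(t,u):u\in\mathcal U(N_t)^n,\ \lambda(u)\le\theta\}.$$
This set is Borel. Indeed, $\lambda$ is strongly lower semicontinuous, and membership in $N_t$ means commuting with countably many Borel fields that generate $N_t'$. The projection $B$ of $\Sigma$ to the base is analytic, hence measurable. It contains every $t$ for which $N_t$ is non-injective, so $\nu(B)>0$ by (Q3).

The Jankov–von Neumann selection theorem gives a measurable section $t\mapsto u(t)$ of $\Sigma$ over $B$. This is a unitary tuple $u$ in a nonzero central summand of $N$. By (Q2), $\|\sum_i u_i(s)\otimes\overline{u_i(t)}\|\le n\theta$ for all $s,t\in B$. Hence $\lambda(u)\le\theta$, and Lemma 2.1 applies. ∎

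Theorem B(1) allows $n=3$ and $\theta=1-1/486$. Therefore
$$\Delta_3(N)\ge(1-1/486)^{-1/2}>1+1/972>1.001.$$
Theorem B(2) and the monotonicity of $\Delta_n$ give the second estimate. This proves Theorem A. ∎

## 6. $C^*$-algebras

Recall that $A$ has the WEP if and only if, whenever $A\subset B$, each $*$-homomorphism from $A$ to a von Neumann algebra extends to a cp contraction from $B$ into that algebra. Quotients of WEP algebras are called QWEP. By results of Kirchberg, QWEP passes to $\ell^\infty$-products and to commutants of von Neumann algebras (see [Oz]).

### Proof of Theorem C

Choose $0<\delta<1$ with $1-(4n+1)\delta\ge(1+\varepsilon)^{-1}$. Then choose $m\ge r$ with $\beta m>2n\log(3/\delta)$. Let $\Omega_k\subset U(k)^m$ be as in (Q6).

Give $\ell^\infty(\Omega_k)\otimes\mathbb M_k$ the uniform tracial state. Let $(M,\tau)$ be the tracial ultraproduct of these algebras along a free ultrafilter. The coordinate functions $s\mapsto s_j$ define unitaries $z_1,\dots,z_m\in M$. For a von Neumann subalgebra $P\subset M$, let $\langle M,e_P\rangle$ be the basic construction, with its canonical trace.

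**Step 1.** *Let $f\in M^n$ with all $\|f_i\|_1\le1$. There is a QWEP von Neumann subalgebra $P=P_f\subset M$ such that*
$$\|f_i-E_P(f_i)\|_1\le4\delta,\qquad\Big\|\sum_j\operatorname{Ad}z_j\Big\|_{B(L^2\langle M,e_P\rangle)}\le\frac m2.\tag{7}$$

Represent the $f_i$ by functions $f_{i,k}$ bounded by some $L$ in operator norm. The unit sphere of $(\mathbb M_k,\|\cdot\|_1)$ has a $\delta$-net with at most $(3/\delta)^{2k^2}$ points. Round the direction of $f_{i,k}(s)$ to this net, and round its $1$-norm down to a multiple of $\delta$. The error is at most $\delta\|f_{i,k}(s)\|_1+\delta$.

The joint level sets of the $n$ rounded functions form a partition $\Pi_k$ of $\Omega_k$ with
$$|\Pi_k|\le(1+L/\delta)^n(3/\delta)^{2nk^2}=o(|\Omega_k|).$$
Let $P_k$ be the algebra of $\mathbb M_k$-valued functions that are constant on the cells, and let $P$ be the ultraproduct of the $P_k$. It is a quotient of the injective algebra $\prod P_k$, so it is QWEP. Since $E_{P_k}$ is an $L^1$-contraction fixing the rounded functions, the first estimate in (7) follows.

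Let $\nu_k$ be the law of $(s,t)$, where $s$ is uniform in $\Omega_k$ and $t$ is uniform in the cell of $s$. Then $\nu_k(s=t)=|\Pi_k|/|\Omega_k|\to0$. Consider the map
$$ae_Pb\longmapsto\big((s,t)\mapsto a_k(s)b_k(t)\big)_k.$$
It is an isometry from the dense subspace $\operatorname{span}Me_PM$ of $L^2\langle M,e_P\rangle$ into the Hilbert space ultraproduct of the spaces $L^2(\nu_k;L^2\mathbb M_k)$. Indeed, on both sides the inner product of $ae_Pb$ and $ce_Pd$ is $\tau(E_P(c^*a)E_P(bd^*))$.

Each vector in the image is represented by uniformly bounded functions, so the set $\{s=t\}$ contributes nothing to its norm. For $s\ne t$, the operator $\sum\operatorname{Ad}z_j$ acts by $y\mapsto\sum s_jyt_j^*$. This has norm at most $m/2$ by (Q6)(b), which proves (7).

**Step 2.** *Embed $M$ diagonally in the QWEP algebra $\mathcal M=\prod_f\langle M,e_{P_f}\rangle$. There is no cp contractive projection $\mathcal M\to M$.*

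Composing such a projection with $\tau$ would give a state invariant under every $\operatorname{Ad}z_j$. Day's convexity argument would give normal states that are almost invariant in norm. By the Powers–Størmer inequality, the square roots of their densities would be almost invariant unit vectors in $\bigoplus_fL^2\langle M,e_{P_f}\rangle$. This contradicts (7).

**Step 3.** *For $x\in M^n$ we have $\|x\|_M\le(1+\varepsilon)\|x\|_{\mathcal M}$.*

Assume $\|x\|_M=1$, so that $\|x_i\|\le1$. The unit ball of $\|\cdot\|_M$ is weak* closed, by weak* compactness of the cp maps in the definition of the decomposable norm. By Hahn–Banach and the density of $M$ in $L^1(M)$, there is $f\in M^n$ with
$$\Big|\sum\tau(f_iy_i)\Big|\le\|y\|_M\quad(y\in M^n),\qquad\Big|\sum\tau(f_ix_i)\Big|>1-\delta.$$
Testing on tuples with one nonzero entry gives $\|f_i\|_1\le1$.

Let $P=P_f$. Compression by $e_P$ in the $f$-th coordinate gives a unital cp map $\mathcal M\to P$ extending $E_P$. Hence
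$$\|x\|_{\mathcal M}\ge\|(E_Px_i)_i\|_M\ge\Big|\sum\tau(E_P(f_i)x_i)\Big|\ge1-(4n+1)\delta.$$

**Step 4.** Choose a surjective $*$-homomorphism $\pi:B\to\mathcal M$ with $B$ having the WEP. Put $I=\ker\pi$ and $A=\pi^{-1}(M)$.

If $A$ had the WEP, then $\pi|_A$ would extend to a cp contraction $B\to M$. This extension vanishes on $I\subset A$, so it would induce a projection $\mathcal M\to M$. By Step 2, $A$ fails the WEP.

Finally, let $x\in A^n$. We have $A^{**}=I^{**}\oplus M^{**}$. The first component of $x$ is its image under a $*$-homomorphism $B\to I^{**}$, and the second is $\pi(x)$. By (Q1) and Step 3,
$$\|x\|_A\le\max\{\|x\|_B,\|\pi(x)\|_M\}\le(1+\varepsilon)\|x\|_B=(1+\varepsilon)\|x\|_{\rm cb}.$$
The last equality holds because $B$ has the WEP [P2]. ∎

### The exact statement for $C^*$-algebras

Although stability fails, Okayasu's exact statement extends to $C^*$-algebras if one grants the solution of the generator problem announced in [OA]. This is the only conditional statement in the paper. Its proof combines an argument of Pisier [P2] with the closing remark of [Ok].

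**Proposition 6.1.** *Assume that every von Neumann algebra with separable predual is singly generated. Then a $C^*$-algebra $A$ has the WEP if and only if $\Delta_3(A)=1$.*

*Proof.* Only the "if" direction needs proof. Let $A\subset B(H)$, and put $M=A^{**}\subset\mathcal N=B(H)^{**}$. By hypothesis and (Q1), $\|x\|_M=\|x\|_{\mathcal N}$ for all $x\in M^3$.

Let $p\in M$ be a $\sigma$-finite projection and let $F\subset pMp$ be finite. The orbit of $F$ under the modular group of a faithful normal state generates a unital subalgebra $Q\subset pMp$ with separable predual. It is the range of a conditional expectation [T, IX.4.2]. Hence $\|x\|_Q=\|x\|_{p\mathcal Np}$ for $x\in Q^3$.

Represent $Q$ in standard form, so that it has a cyclic vector. By assumption, $Q'$ is generated by two unitaries $w_1,w_2$. Let $U_1,U_2$ be the generators of $C^*(\mathbb F_2)$, and put $U_0=1$, $w_0=1$. The decomposable norm of a triple is the maximal tensor norm of $\sum U_i\otimes x_i$ [P2]. Thus the map
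$$\sum U_i\otimes x_i\longmapsto\sum w_ix_i\qquad(x_i\in Q)$$
is contractive for the norm of $C^*(\mathbb F_2)\otimes_{\max}p\mathcal Np$.

This map is unital and $Q$-bimodular. By Smith's theorem (see [P2]), a contraction that is bimodular over a cyclic representation is completely contractive. So the map extends to a unital cp map $\phi$ on the whole tensor product. The unitaries $U_i\otimes1$ lie in the multiplicative domain of $\phi$. Hence $y\mapsto\phi(1\otimes y)$ is a cp projection of $p\mathcal Np$ onto $\{w_1,w_2\}'=Q$.

Take point-weak* limits, first over $F$ and then over $p$. We obtain a cp contractive projection $B(H)^{**}\to A^{**}$, which is equivalent to the WEP. ∎
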